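\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,paralist}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{{\mathbb H^d}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\C}{\mathcal C}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title{Conformal covariance at infinity for the random connection model\\ on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider finite-range random connection models on $\Hd$, such as the Poisson Boolean model, in any dimension $d\ge2$. At every intensity below the uniqueness threshold $\lambda_u$, we prove that the connection probabilities have the structure predicted for a conformal field theory on the sphere at infinity. The two-point function is asymptotic to $A\e^{-\Delta r}$. All rescaled $n$-point functions converge to M\"obius covariant limits. These limits satisfy an operator product expansion to all orders, with a discrete spectrum of scaling dimensions. The range of validity includes the critical intensity $\lambda_c$, where $\Delta=d-1$, and the whole interval $(\lambda_c,\lambda_u)$. The proof needs no small parameter. It shows that non-uniqueness forces a transfer semigroup to be eventually compact.
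\end{abstract}

\section{Introduction}

\paragraph{Motivation.}
Dickson and Heydenreich \cite{DH25} ask how the geometry of the ambient space is reflected in the connectivity of the random connection model (RCM). For $\mathbb H^2$ and $\mathbb H^3$ they show that the exponents governing the size of near-critical clusters take their mean-field values. These values are shared with trees and with high-dimensional Euclidean space, so they retain little of the geometry. The spatial information is carried by the connection probabilities, which also remain meaningful in the phase with infinitely many infinite clusters.

Physics makes a precise prediction for these probabilities. The isometries of $\Hd$ act on the sphere at infinity as M\"obius maps, and a local model on $\Hd$ is expected to induce a conformal theory on that sphere, whether or not the model is critical \cite{Wit98,PPT17}. Correlations should have M\"obius covariant boundary limits, and these should obey an operator product expansion. We prove this for the RCM at all intensities $\lambda<\lambda_u$.

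\paragraph{The model.}
We use the upper half-space model $\Hd=\R^{d-1}\times(0,\infty)$. A point $x=(\bar x,h(x))$ has \emph{horizontal position} $\bar x$ and \emph{height} $h(x)$, and $o=(0,1)$. We write $\dist$ for hyperbolic distance, $|\cdot|$ for the Euclidean norm, and $\mathrm dx=h^{-d}\dd\bar x\dd h$ for hyperbolic volume.

Let $\eta$ be a Poisson process of intensity $\lambda\dd x$. The graph $\xi$ has vertex set $\eta$, and each pair $x,y$ is joined independently with probability $\varphi(x,y)=\varphi(\dist(x,y))$. Superscripts, as in $\xi^{x_1,\dots,x_n}$, indicate added vertices. Throughout, $\varphi$ is measurable and
\begin{equation}\label{eq:phi}
 \varphi_0\mathbf 1_{\{r\le r_0\}}\le\varphi(r)\le\mathbf 1_{\{r\le\rho\}}
 \qquad\text{for some }\varphi_0>0\text{ and }0<r_0\le\rho<\infty .
\end{equation}
The Poisson Boolean model of any radius is an example. Set
\[
 \lambda_c=\inf\{\lambda:\xi\text{ a.s.\ has an infinite cluster}\},\qquad
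 \lambda_u=\inf\{\lambda:\xi\text{ a.s.\ has exactly one infinite cluster}\}.
\]
We have $0<\lambda_c<\infty$ by \cite[Proposition 1.1]{DH25}.

A \emph{pattern} is a partition $\pi$ of $[n]=\{1,\dots,n\}$ without singleton blocks. Let $\tau_\pi(x_1,\dots,x_n)$ be the probability that, for all $i$ and $j$, the vertices $x_i$ and $x_j$ are connected in $\xi^{x_1,\dots,x_n}$ if and only if $i$ and $j$ lie in the same block. For the pattern with one block we write $\tau_n$. The two-point function $\tau_2(x,y)$ is also written $\tau_\lambda(x,y)$, or $\tau_\lambda(r)$ with $r=\dist(x,y)$.

\subsection{Results}

In all three theorems, $d\ge2$ is arbitrary and \eqref{eq:phi} is assumed. We start with two points.

\begin{theorem}[Two-point function]\label{thm:two}
Let $0<\lambda<\lambda_u$. There are $\Delta=\Delta(\lambda)$, $A$ and $c$ in $(0,\infty)$ such that
\[
 \tau_\lambda(r)=A\e^{-\Delta r}\big(1+O(\e^{-cr})\big)\qquad\text{as }r\to\infty .
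\]
Moreover, there is a set $\Sigma=\Sigma(\lambda)\subset\{z\in\mathbb C:\re z\ge0\}$ with the following property. For every $M>0$, only finitely many $z\in\Sigma$ have $\re z\le M$, and there are polynomials $p_z$ with
\[
 \tau_\lambda(r)=\sum_{z\in\Sigma,\ \re z\le M}p_z(r)\e^{-zr}+O(\e^{-Mr}).
\]
\end{theorem}

Here $\Delta$ is a scaling dimension, unrelated to the gap exponent denoted by the same letter in \cite{DH25}. Our main result is that $\Delta$ and $\Sigma$ govern all connection probabilities at infinity.

\begin{theorem}[Conformal structure at infinity]\label{thm:main}
Let $0<\lambda<\lambda_u$, and let $\Delta$, $A$, $\Sigma$ be as above.
\begin{enumerate}[(a)]
\item \emph{Existence.} For every pattern $\pi$ and distinct $u_1,\dots,u_n\in\R^{d-1}$, the limit
\[
 G_\pi(u_1,\dots,u_n)=\lim_{h_1,\dots,h_n\to0}(h_1\cdots h_n)^{-\Delta}\,
 \tau_\pi\big((u_1,h_1),\dots,(u_n,h_n)\big)
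\]
exists and is finite. The convergence is locally uniform, and $G_\pi$ is continuous. The function $G_n$ belonging to the one-block pattern is strictly positive.

\item \emph{Covariance.} If $g$ is a M\"obius map of $\R^{d-1}\cup\{\infty\}$ with conformal factor $|g'|$, and $g(u_i)\ne\infty$ for all $i$, then
\[
 G_\pi\big(g(u_1),\dots,g(u_n)\big)=G_\pi(u_1,\dots,u_n)\prod_{i=1}^n|g'(u_i)|^{-\Delta}.
\]
In particular, for some $A_3\in(0,\infty)$,
\[
 G_2(u_1,u_2)=\frac{A}{|u_1-u_2|^{2\Delta}},\qquad
 G_3(u_1,u_2,u_3)=\frac{A_3}{|u_1-u_2|^{\Delta}|u_2-u_3|^{\Delta}|u_3-u_1|^{\Delta}} .
\]

\item \emph{Operator product expansion.} For every $k\ge1$ and $M>0$ there is a finite square matrix $D$ with eigenvalues in $\Sigma$ such that the following holds. If $u=(u_1,\dots,u_k)$ are distinct, $v=(v_1,\dots,v_m)$ are distinct and non-zero, and $\pi$ is a pattern on $[k+m]$, then
\[
 G_\pi(\varepsilon u,v)=\varepsilon^{-k\Delta}\Big(\mathbf a(u)\,\varepsilon^{D}\,\mathbf b_\pi(v)+O(\varepsilon^M)\Big)\qquad\text{as }\varepsilon\searrow0 .
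\]
The row vector $\mathbf a(u)$ does not depend on $m$, $\pi$ or $v$, and the column vector $\mathbf b_\pi(v)$ does not depend on $u$.

\item \emph{Fusion rule.} For $u_1\neq u_2$ and $v$ as in (c), with $m\ge1$,
\[
 \lim_{\varepsilon\searrow0}\varepsilon^{\Delta}G_{m+2}(\varepsilon u_1,\varepsilon u_2,v)
 =\frac{A_3}{A}\,|u_1-u_2|^{-\Delta}\,G_{m+1}(0,v).
\]
\end{enumerate}
\end{theorem}

Thus, when a group of points coalesces, $G_\pi$ expands to all orders in terms $\varepsilon^{z-k\Delta}(\log\varepsilon)^j$ with $z\in\Sigma$. Each coefficient is a finite sum of products of a function of the coalescing points and a function of the remaining points. One discrete set $\Sigma$ serves for all patterns.

The range of intensities is optimal apart from its endpoint, because for $\lambda>\lambda_u$ the FKG inequality bounds $\tau_\lambda$ away from zero. The critical point lies inside this range, and its scaling dimension can be computed.

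\begin{theorem}[The critical point]\label{thm:crit}
We have $\lambda_c<\lambda_u$. Furthermore, $\Delta(\lambda)>d-1$ for $\lambda<\lambda_c$, and $\Delta(\lambda_c)=d-1$. In particular $\tau_{\lambda_c}(r)\sim A\e^{-(d-1)r}$, and the triangle diagram is finite at $\lambda_c$.
\end{theorem}

The expansions above are asymptotic, and we do not claim that they converge as series. We do not treat $\lambda=\lambda_u$, or connection functions of unbounded range.

\subsection{Related work}

On graphs, non-uniqueness in the hyperbolic plane was studied by Benjamini and Schramm \cite{BS01} and by Lalley \cite{Lal01}, who analysed the dimension of the limit sets of clusters. Hutchcroft \cite{Hut19} proved $p_c<p_u$ and the triangle condition on non-amenable quasi-transitive hyperbolic graphs. A recent preprint \cite{OAI26} obtains $p_c<p_{2\to2}\le p_u$ on all non-amenable quasi-transitive graphs, where $p_{2\to2}$ is the threshold for $L^2$-boundedness of the two-point function. In the continuum, non-uniqueness phases were found by Tykesson \cite{Tyk07} and Dickson \cite{Dic25}, in dimensions $d\geq3$ for sufficiently spread-out models. These works provide bounds and exponents. To our knowledge, the boundary limits in Theorem~\ref{thm:main} had not been constructed for percolation in $\Hd$ at any intensity. We need no $L^2$ condition.

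The closest precursor of our geometric estimate is due to Czajkowski \cite{Cza18}. For transitive graphs in $\Hd$, he proves horizontal decay of connections outside a horoball when $p<p_0$. The threshold $p_0\le p_u$ is defined so that clusters are bounded in the half-space model below it, and he suggests that $p_0=p_u$ for cocompact reflection groups. We have to reach $\lambda_u$ without any such boundedness assumption.

Several of our steps adapt known ideas.
\begin{compactitem}
\item Lemma~\ref{lem:BK} is a version of the Burton--Keane theorem \cite{BK89} relative to an amenable group of symmetries, as in \cite{Tim06,HP24,TT25}.
\item The sprinkling in Lemma~\ref{lem:light} follows H\"aggstr\"om and Peres \cite{HP99}.
\item Lemma~\ref{lem:sharp} is a variant of Vanneuville's stochastic comparison \cite{Van23}, which Higgs \cite{Hig25} carried over to the RCM. Counting only the vertices in a subset follows Hutchcroft and Pan \cite{HP24}.
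\item The final summation over the highest vertex of a path is taken from \cite{Cza18}.
\item Proposition~\ref{prop:ancona} is a percolation analogue of Ancona's inequalities for Green functions; see \cite{Gou14}.
\item Decoupling across a unique crossing cluster goes back to Kesten \cite{Kes86}.
\item Section~\ref{sec:crit} combines Theorem~\ref{thm:two} with arguments of Hutchcroft \cite{Hut16,Hut20}.
\end{compactitem}

\paragraph{Connection with conformal field theory.}
The conformal structure of boundary correlations in $\Hd$ is a basic ingredient of the AdS/CFT correspondence \cite{Wit98,PPT17}. Numerical evidence for the Ising model on hyperbolic tilings appears in \cite{ACH21,ON24}. Our transfer semigroup is a probabilistic form of what is called radial quantisation in that literature. In Euclidean space, conformal covariance of connection probabilities is a feature of the critical point, proved on the triangular lattice by Camia \cite{Cam24}. Subcritical Euclidean connections instead have Ornstein--Zernike asymptotics, with a polynomial prefactor \cite{CI02}. In $\Hd$ the symmetry is present from the start, and the difficulty is to show that the limits and expansions exist.

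\subsection{Outline of the Paper}

Section~\ref{sec:glue} collects standard tools and proves a gluing lemma. Section~\ref{sec:transfer} begins with the geometric input, Proposition~\ref{prop:slab}: below $\lambda_u$, paths between two separated half-spaces pass near their common perpendicular. We deduce that the transfer semigroup is eventually compact and has a simple leading eigenvalue. Theorems~\ref{thm:two} and~\ref{thm:main} follow in Section~\ref{sec:limits}, and Theorem~\ref{thm:crit} in Section~\ref{sec:crit}. Finally, Section~\ref{sec:slabproof} proves Proposition~\ref{prop:slab}, independently of Sections~\ref{sec:transfer}--\ref{sec:crit}. This is where the hypothesis $\lambda<\lambda_u$ enters.

\section{Gluing Connections}\label{sec:glue}

Horizontal translations, dilations $x\mapsto\e^tx$, and the inversion $x\mapsto x/|x|^2$ are isometries. Let $\gamma=\{0\}\times(0,\infty)$, and call $\ell(x)=\log|x|$ the \emph{level} of $x$. The sets $\{\ell\le t\}$ are half-spaces with boundary orthogonal to $\gamma$. Both $\ell$ and $\log h$ are $1$-Lipschitz, and
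\begin{equation}\label{eq:geom}
 |x-y|=2\sqrt{h(x)h(y)}\,\sinh\big(\tfrac12\dist(x,y)\big),\qquad \cosh\dist(x,\gamma)=|x|/h(x).
\end{equation}

We use the following facts. For the first three see \cite[Section 2]{HHLM22}; their proofs do not involve the geometry of the ambient space.
\begin{compactitem}
\item \emph{Mecke's formula.} $\E\sum_{y\in\eta}F(y,\xi)=\lambda\int\E F(y,\xi^y)\dd y$ for $F\geq0$, and likewise for tuples of distinct vertices.
\item \emph{FKG.} Two non-negative functions that both increase, or both decrease, on adding vertices and edges are positively correlated. The intensity may be inhomogeneous.
\item \emph{BK.} Consider finitely many events, each asking for a path in a prescribed region between prescribed sets or added vertices. The probability that they are witnessed by paths sharing no edge and no Poisson vertex is at most the product of their probabilities.
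\item \emph{Ergodicity.} An event invariant under horizontal translations, or under the translations along a geodesic, has probability $0$ or $1$. This follows by approximation with local events.
\item \emph{Mass transport.} If vertices send mass to each other by an isometry-invariant rule, then the expected masses sent from and received in a ball are equal. This follows from Mecke's formula, since any two points are exchanged by an isometry.
\end{compactitem}
Constants $c,C\in(0,\infty)$ may change from line to line and may depend on $d$, $\varphi$ and $\lambda$.

For the next lemma, consider the RCM on a Borel set $U$ together with a deterministic, locally finite set of extra vertices. The extra vertices attach to Poisson vertices according to $\varphi$, and may be joined among themselves in any prescribed way. A \emph{source} is either a set of extra vertices or a Borel subset of $U$. In connection events, a subset of $U$ stands for the Poisson vertices in it.

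\begin{lemma}\label{lem:glue}
Let $B\subset U$ be bounded and convex with non-empty interior, and let $S_1,\dots,S_n$ be sources. Then
\[
 \p(\text{some cluster meets all of }S_1,\dots,S_n)\ge c\prod_{i=1}^n\p(S_i\lra B).
\]
The constant $c\in(0,1]$ depends only on $n$, $\varphi$, the isometry class of $B$, and a lower bound on $\lambda$.
\end{lemma}

\begin{proof}
By FKG, all the events $S_i\lra B$ occur with probability at least $\prod_i\p(S_i\lra B)$. A shortest path from $S_i$ to $B$ contains exactly one Poisson vertex of $B$. Colour each Poisson vertex of $B$ blue independently with probability $1/2$. Then, with probability at least $2^{-n}\prod_i\p(S_i\lra B)$, every $S_i$ is connected to some Poisson vertex $z_i\in B$ in the graph without blue vertices.

Condition on that graph. The blue vertices form an independent Poisson process of intensity $\lambda/2$ on $B$. On the geodesic from $z_i$ to $z_{i+1}$ mark $m$ points, including both ends, with consecutive distances at most $r_0/3$. Here $m$ depends only on $B$ and $r_0$. A ball of radius $r_0/3$ centred in $B$ meets $B$ in volume at least some $v(B)>0$.

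Split the blue process into $nm$ independent processes of equal intensity, and assign a different one to each marked point. With probability at least $(1-\e^{-\lambda v(B)/(2nm)})^{nm}$, each has a vertex within $r_0/3$ of its marked point. Consecutive vertices are then within distance $r_0$. With conditional probability at least $\varphi_0^{n(m+1)}$, they connect $z_1,\dots,z_n$.
\end{proof}

\section{The Transfer Semigroup}\label{sec:transfer}

In this section and the next, $\lambda\in(0,\lambda_u)$ is fixed.

\subsection{Clusters in slabs}

\begin{definition}
The \emph{slab} $S(s,t]$ is the set $\{s<\ell\le t\}$. For $t-s\ge\rho$, its \emph{entry layer} is $S(s,s+\rho]$ and its \emph{exit layer} is $S(t-\rho,t]$. A \emph{crossing} is a path in the slab from the entry layer to the exit layer. A \emph{crossing component} is a component of the graph induced on the slab that contains a crossing. Let $\kappa(t)$ be the probability that $S(0,t]$ has a crossing. Put $L=2\rho+1$, and define the bounded convex \emph{boxes}
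\[
 B_t^R=\{x\in S(t-L,t]:\dist(x,\gamma)\le R\},\qquad B_t=B_t^1 .
\]
\end{definition}

Slabs have infinite volume, so it is not evident that $\kappa(t)<1$ for any $t$. This is a consequence of the next proposition, which is proved in Section~\ref{sec:slabproof}.

\begin{prop}\label{prop:slab}
Let $\lambda<\lambda_u$, and let $q(R)$ be the probability that $S(0,L]$ has a crossing with no vertex in $B_L^R$. Then $q(R)\to0$ as $R\to\infty$.
\end{prop}

A box contains finitely many vertices, so $S(0,L]$ a.s.\ has finitely many crossing components. Also $1-\kappa(L)\ge(1-q(R))\,\p(\eta\cap B_L^R=\emptyset)>0$ for large $R$.

The function $\kappa$ is non-increasing. Disjoint slabs are independent, so $\kappa(s+t)\le\kappa(s)\kappa(t)$ for $s,t\ge\rho$. By Fekete's lemma we may define
\begin{equation}\label{eq:Delta}
 \Delta=-\lim_{t\to\infty}t^{-1}\log\kappa(t)>0,\qquad\text{and}\qquad\kappa(t)\ge\e^{-\Delta t}\quad(t\ge\rho).
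\end{equation}
Finiteness of $\Delta$ is part of Lemma~\ref{lem:route}. By BK,
\begin{equation}\label{eq:jcross}
 \p\big(S(0,t]\text{ has at least $j$ crossing components}\big)\le\kappa(t)^j .
\end{equation}

\subsection{Compactness and the spectrum}

A half-space $\{\ell\le t\}$ is joined to its complement only through the vertices in its \emph{collar} $S(t-\rho,t]$. We record their positions, and how they are connected inside the half-space to each other and to $k$ labelled vertices.

\begin{definition}
For $k\ge0$, a \emph{state} $\sigma\in\Ecal_k$ consists of a locally finite set $\zeta\subset S(-\rho,0]$ and an equivalence relation on $\zeta\sqcup[k]$. The elements of $[k]$ are \emph{labels}. A label is \emph{alive} if it is equivalent to a point of $\zeta$, and \emph{dead} otherwise.

To evolve $\sigma$ for a time $t$, sample the RCM on $S(0,t]$ together with its edges to $\zeta$, and form the equivalence relation generated by $\sigma$ and these edges. Restrict it to the labels and the vertices in $S(t-\rho,t]$, and dilate by $\e^{-t}$. The result is $X_t\in\Ecal_k$. Put $P_tf(\sigma)=\E_\sigma f(X_t)$.
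\end{definition}

Enumerating $\zeta$ measurably makes $\Ecal_k$ a standard Borel space. By independence and dilation invariance, $(P_t)_{t\ge0}$ is a Markov semigroup, and $P_tf(\sigma)$ is measurable in $t$. It acts on the bounded measurable complex functions on $\Ecal_k$, with the supremum norm. The class of a dead label never changes.

\begin{prop}\label{prop:spec}
There is a set $\Sigma\subset\{\re z\ge0\}$, with finitely many points in each half-plane $\{\re z\le M\}$, such that the following holds. For all $k$ and $M>0$ there are a bounded finite-rank projection $\Pi_M$, and an operator $D$ on its range with eigenvalues in $\Sigma\cap\{\re z\le M\}$, such that
\begin{equation}\label{eq:spec}
 \|P_t-\e^{-tD}\Pi_M\|\le C\e^{-Mt}\qquad(t\ge0).
\end{equation}
\end{prop}

The proof rests on the following lemma. Its last step is the classical Dunford--Pettis argument.

\begin{lemma}\label{lem:compact}
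For every $k$, the operator $P_{2L}$ is compact.
\end{lemma}

\begin{proof}
Let $\omega$ be the graph on $S(0,L]$. A component of $\omega$ that misses the entry layer has no edge to $\zeta$. Hence $X_L$ is determined by $\omega$ and by the equivalence relation induced on the crossing components and the labels. The number $N(\omega)$ of equivalence relations on this set is a.s.\ finite.

Let $\nu$ be the law of the state obtained from $\omega$ and a uniformly chosen such relation. It does not depend on the initial state, and for all $f\ge0$ and $n\geq1$,
\begin{equation}\label{eq:dom}
 \sup_\sigma P_Lf(\sigma)\le n\,\nu(f)+\|f\|\,\p(N>n).
\end{equation}
In particular $P_L(\sigma,\cdot)\ll\nu$ for every $\sigma$.

Now let $\|f_j\|\le1$. Since $L^1(\nu)$ is separable, a subsequence converges weak-$*$ in $L^\infty(\nu)$ to some $f$ with $\|f\|\le1$. Along it, $g_j=P_L(f_j-f)$ tends to $0$ pointwise, so $\nu(|g_j|)\to0$. Applying \eqref{eq:dom} to $|g_j|$ gives $\limsup_j\|P_{2L}(f_j-f)\|\le2\p(N>n)$ for every $n$. Thus $P_{2L}f_j\to P_{2L}f$ uniformly along the subsequence.
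\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spec}]
Let $\Pi_M$ be the spectral projection of $P_{2L}$ for the eigenvalues of modulus at least $\e^{-2LM}$. It has finite rank and commutes with every $P_t$. On its kernel, $P_{2L}$ has spectral radius less than $\e^{-2LM}$, so there $\|P_t\|\le C\e^{-Mt}$. On its range, $(P_t)$ is a measurable semigroup of invertible matrices, and is therefore of the form $\e^{-tD}$. This proves \eqref{eq:spec}.

Let $\Sigma$ be the set of all $z$ for which, for some $k$, there is $f\ne0$ with $P_tf=\e^{-zt}f$ for all $t$. It remains to show that only finitely many such $z$ have $\re z\le M$, even though $k$ is arbitrary.

The \emph{type} of a state is its partition of the labels, together with the information of which blocks are alive. Any change of type decreases the number of living blocks. Given $f$ and $z$, choose a type on which $f$ does not vanish identically, with the least possible number $j$ of living blocks. The restriction of $f$ to this type is an eigenfunction, with the same $z$, of the semigroup killed at a change of type.

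Discard the dead blocks and keep one label from each living block. This identifies the killed semigroup with the compression $P_t^{(j)}$ of $P_t$ to those states of $\Ecal_j$ whose labels are all alive and pairwise inequivalent. By \eqref{eq:jcross}, $\|P^{(j)}_t\|\le\kappa(t)^j$, so $\re z\ge j\Delta$. Hence $\re z\le M$ forces $j\le M/\Delta$. Each $P^{(j)}_{2L}$ is compact. By the argument of the first paragraph, each $j$ contributes finitely many $z$ with $\re z\le M$.
\end{proof}

\subsection{Crossing probabilities}

For $t\geq L$, let $\beta(t)$ be the probability that $B_L\lra B_t$ within $S(0,t]$.

\begin{prop}\label{prop:ancona}
For all large $t$, both $\kappa(t)$ and $\beta(t)$ lie between $c\e^{-\Delta t}$ and $C\e^{-\Delta t}$.
\end{prop}

We first show that a long connection can be steered to the axis at bounded cost, whatever the initial state. For $\sigma\in\Ecal_1$, let $a_t(\sigma)$ be the probability that the label is alive at time $t$. For $t\ge L$, let $b_t^R(\sigma)$ be the probability that, in the evolution up to time $t$, the label is connected to a vertex of $B_t^R$. Write $b_t=b_t^1$.

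\begin{lemma}\label{lem:route}
We have $\Delta<\infty$. Moreover, for all $\sigma\in\Ecal_1$ and $t\ge L$,
\[
 a_t(\sigma)\le Cb_t(\sigma)+C\e^{-(\Delta+1)t}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:glue} with $B=B_t\cup B_{t+L}$, the sources being the class of the label and $B_{t+L}$. Apply it again with $B=B_t^R$ for $R\geq1$, the sources being the class of the label and $B_t$. This gives
\begin{equation}\label{eq:b}
 b_{t+L}\ge c_0b_t,\qquad b_t^R\le C_Rb_t ,
\end{equation}
where $c_0$ does not depend on $R$, and neither constant depends on $t$ or $\sigma$. Since $\kappa(t)\ge b_{t+L}(\sigma)$, and $b_L(\sigma)>0$ for some $\sigma$, we get $\Delta<\infty$.

If the label is alive at time $t$, then it is alive at time $t-L$ and is connected to a crossing of $S(t-L,t]$. That crossing either visits $B_t^R$ or avoids it. By independence,
\[
 a_t\le b_t^R+q(R)\,a_{t-L}.
\]
By Proposition~\ref{prop:slab}, we can fix $R$ with $q=q(R)\le\min\{c_0/2,\e^{-(\Delta+1)L}\}$. Iterating $J=\lfloor t/L\rfloor$ times and using \eqref{eq:b},
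\[
 a_t\le C_R\sum_{j=0}^{J-1}q^jb_{t-jL}+q^J\le2C_Rb_t+\e^{-(\Delta+1)(t-L)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ancona}]
Let $\kappa'(t)$ be the probability that the entry layer of $S(0,t]$ is connected to $B_t$ within this slab. Start the evolution at time $\rho$, from the random state in which all vertices of the entry layer are equivalent to the label. Averaging Lemma~\ref{lem:route} over this state gives $\kappa(t)\le C\kappa'(t)+C\e^{-(\Delta+1)t}$ for $t\geq2L$.

By inversion symmetry, $\kappa'(t)$ is also the probability that $B_L$ is connected to the exit layer within the slab. Now start at time $L$, from the state generated by the graph on $S(0,L]$ with the label attached to all vertices of $B_L$. This gives $\kappa'(t)\le C\beta(t)+C\e^{-(\Delta+1)t}$. In view of \eqref{eq:Delta}, for large $t$,
\begin{equation}\label{eq:kb}
 \e^{-\Delta t}\le\kappa(t)\le C\beta(t).
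\end{equation}

Lemma~\ref{lem:glue} with $B=B_s$ gives $\beta(s+t-L)\ge c\beta(s)\beta(t)$. Also $\beta(s)\le\kappa(s-2L)$ for large $s$. For $t>L$ and large $n$, therefore,
\[
 (c\beta(t))^n\le\beta\big(L+n(t-L)\big)\le\kappa\big(n(t-L)-L\big).
\]
Taking $n$th roots and letting $n\to\infty$ gives $c\beta(t)\le\e^{-\Delta(t-L)}$. Together with \eqref{eq:kb}, this proves the proposition.
\end{proof}

\subsection{The leading eigenvalue}

The functions on $\Ecal_1$ that vanish when the label is dead form a closed invariant subspace. Let $Q_t$ be the restriction of $P_t$ to it, and let $\mathbf 1_+$ be the indicator that the label is alive. Thus $Q_t\mathbf 1_+=a_t$.

\begin{prop}\label{prop:PF}
There are a bounded function $\psi\ge0$ and a finite measure $\mu$ on the states with a living label such that
\[
 \|\e^{\Delta t}Q_tf-\mu(f)\psi\|\le C\e^{-ct}\|f\|\qquad(t\geq0).
\]
\end{prop}

\begin{proof}
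\textbf{Step 1.} We have $\kappa(t+\rho)\le\sup_\sigma a_t(\sigma)\le\kappa(t)$ for $t\ge\rho$. The lower bound comes from attaching the label to a whole entry layer, as above. Hence $\e^{\Delta t}\|Q_t\|$ is bounded above and below.

The operator $Q_{2L}$ is compact, so \eqref{eq:spec} holds for $Q_t$ as well. Take $M>\Delta$. Then all eigenvalues of $D$ have real part at least $\Delta$, some have real part equal to $\Delta$, and the latter have no non-trivial Jordan blocks. So
\begin{equation}\label{eq:periph}
 \e^{\Delta t}Q_t=\sum_{\theta\in\Theta}\e^{-\mathrm i\theta t}\Pi^\theta+O(\e^{-ct})
\end{equation}
for a finite non-empty set $\Theta\subset\R$ and non-zero, mutually annihilating projections $\Pi^\theta$. Choose $t_j\to\infty$ with $\e^{-\mathrm i\theta t_j}\to1$ for all $\theta\in\Theta$. Then
\[
 \Pi:=\sum_{\theta\in\Theta}\Pi^\theta=\lim_j\e^{\Delta t_j}Q_{t_j}
\]
is a non-zero positive projection. Put $\psi=\Pi\mathbf 1_+$. Since $|\Pi f|\le\|f\|\psi$, we have $\psi\ne0$.

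\medskip\noindent\textbf{Step 2.} We claim that if $0\le g\le\mathbf 1_+$ and $\Pi g\ne0$, then $\Pi g\ge c_g\psi$ for some $c_g>0$.

For large $j$, the norm $\|Q_{t_j}g\|$ is of order $\e^{-\Delta t_j}$, whereas $\kappa(t_j-\rho)^2=O(\e^{-2\Delta t_j})$. We can therefore fix $s\ge L$ and $\sigma_0$ with
\begin{equation}\label{eq:s}
 Q_{s+\rho}g(\sigma_0)>\kappa(s)^2 .
\end{equation}
Let $\omega$ be the graph on a slab $S(t,t+s]$. Suppose that it has exactly one crossing component $\Gamma$. Then the label is alive at time $t+s$ if and only if it is connected to $\Gamma$. In that case $X_{t+s}$ equals the state $\Phi(\omega)$ generated by $\omega$ alone, with the label attached to $\Gamma$. Put $w(\omega)=g(\Phi(\omega))$ if there is exactly one crossing component, and $w(\omega)=0$ otherwise.

Taking $t=\rho$, we see from \eqref{eq:s} and \eqref{eq:jcross} that, with positive probability, $w(\omega)>0$ and $\Gamma$ is adjacent to a Poisson vertex of $S(t-\rho,t]$. By dilation invariance there is $R\geq1$ such that
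\[
 c_1:=\E\big[w(\omega)\,\mathbf 1\{\Gamma\text{ is adjacent to a Poisson vertex of }B_t^R\}\big]
\]
is positive and independent of $t\ge L$.

Now start from any $\sigma$ and condition on $\omega$. Apply Lemma~\ref{lem:glue} with $U=S(0,t]$ and $B=B_t^R$, the sources being the class of the label and $\Gamma$. Together with Lemma~\ref{lem:route} and $a_t\ge a_{t+s}$, this gives
\[
 Q_{t+s}g(\sigma)\ge c\,c_1b_t(\sigma)\ge c_g\,a_{t+s}(\sigma)-C\e^{-(\Delta+1)t}.
\]
Multiply by $\e^{\Delta(t+s)}$ and let $t+s=t_j\to\infty$. The claim follows.

\medskip\noindent\textbf{Step 3.} Let $f$ be a real function in the range of $\Pi$, and let $\alpha$ be the largest number with $f\ge\alpha\psi$. It exists because $|f|\le\|f\|\psi$ and $\psi\neq0$. The function $g=f-\alpha\psi$ is non-negative and satisfies $\Pi g=g$. If $g\ne0$, Step 2 contradicts the maximality of $\alpha$.

So $\Pi$ has rank one, say $\Pi f=\mu(f)\psi$, and $\Theta$ is a single point $\theta$. Since $Q_t\psi=\e^{-(\Delta+\mathrm i\theta)t}\psi$ is non-negative for all $t$, we have $\theta=0$. Now \eqref{eq:periph} is the required estimate. For any $\sigma$ with $\psi(\sigma)>0$, it exhibits $\mu$ as the total variation limit of the measures $\e^{\Delta t}Q_t(\sigma,\cdot)/\psi(\sigma)$. Hence $\mu$ is a finite measure.
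\end{proof}

\section{Connection Probabilities at Infinity}\label{sec:limits}

Let $\iota$ be the law of the state generated by $\xi^o$ in $\{\ell\le0\}$, with the label attached to $o$. Let $\iota_t$ be the restriction of $\iota P_t$ to the states with a living label. By Proposition~\ref{prop:PF},
\begin{equation}\label{eq:TV}
 \|\e^{\Delta t}\iota_t-\hat\mu\|_{\mathrm{TV}}\le C\e^{-ct},\qquad\text{where }\hat\mu=\iota(\psi)\mu .
\end{equation}
Lemma~\ref{lem:glue} with $B=B_L$, and Proposition~\ref{prop:ancona}, show that for large $t$
\begin{equation}\label{eq:onearm}
 \p(o\lra B_t\text{ in }\xi^o)\ge c\beta(t)\ge c\e^{-\Delta t}.
\end{equation}

\subsection{Existence and covariance}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Choose $\delta>0$ with $|u_i-u_j|>2\delta$ for $i\ne j$. The Euclidean half-balls $H_i=\{x:|x-(u_i,0)|\le\delta\}$ are disjoint hyperbolic half-spaces. Let $x_i=(u_i,h_i)$ with $h_i<\delta$, and put $t_i=\log(\delta/h_i)$. A translation followed by a dilation maps $x_i$ to $o$ and $H_i$ to $\{\ell\le t_i\}$. The graphs inside the $H_i$ therefore generate independent states with laws $\iota P_{t_i}$.

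Given these states $\sigma_1,\dots,\sigma_n$, the conditional probability of the pattern $\pi$ is a function $F(\sigma_1,\dots,\sigma_n)\in[0,1]$. It depends on $u$, $\delta$ and $\pi$, but not on the heights. If the $i$th label is dead, then the cluster of $x_i$ lies in $H_i$. In that case $F=0$, because $\pi$ has no singletons. By \eqref{eq:TV},
\begin{equation}\label{eq:npoint}
 \prod_ih_i^{-\Delta}\,\tau_\pi(x_1,\dots,x_n)
 =\delta^{-n\Delta}\int F\dd\bigotimes_i\big(\e^{\Delta t_i}\iota_{t_i}\big)
 =\delta^{-n\Delta}\Big(\int F\dd\hat\mu^{\otimes n}+O\big(\max_i(h_i/\delta)^c\big)\Big).
\end{equation}
The implied constant does not depend on $u$, so the convergence is locally uniform.

The function $\tau_\pi$ is continuous wherever its arguments are more than $\rho$ apart. Indeed, we can move $x_i$ to $x_i'$ so that its set of neighbours changes with probability at most $\lambda\int|\varphi(x_i,y)-\varphi(x_i',y)|\dd y$, which tends to $0$ as $x_i'\to x_i$. Hence $G_\pi$ is continuous.

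Finally, the box in $H_i$ that corresponds to $B_{t_i}$ does not depend on $h_i$. Apply Lemma~\ref{lem:glue} with the sources $x_1,\dots,x_n$ and a ball containing these $n$ boxes. With \eqref{eq:onearm} this gives $\tau_n\ge c\prod_ih_i^\Delta$, so $G_n>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $F(\sigma)$ be the probability that, starting from $\sigma\in\Ecal_1$ and filling in all of $\{\ell>0\}$, the label is connected to an added vertex at $(0,\e)$. Then $\tau_\lambda(r)=\iota P_{r-1}F$ for $r\geq1$, and $F$ vanishes when the label is dead. The two expansions follow from Propositions~\ref{prop:PF} and~\ref{prop:spec}.

By \eqref{eq:geom}, $\e^{\dist(x_1,x_2)}\sim|u_1-u_2|^2/(h_1h_2)$ as $h_1,h_2\to0$. Hence $G_2(u_1,u_2)=A|u_1-u_2|^{-2\Delta}$, and $A>0$ because $G_2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Extend $g$ to an isometry of $\Hd$, and write $g(u_i,h_i)=(u_i',h_i')$. As $h_i\to0$, we have $u_i'\to g(u_i)$ and $h_i'/h_i\to|g'(u_i)|$. The function $\tau_\pi$ is isometry invariant, so the covariance follows from the continuity and locally uniform convergence in (a).

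The M\"obius group is transitive on triples of distinct points, and $|g(u)-g(v)|^2=|g'(u)||g'(v)||u-v|^2$. This determines $G_3$ up to a constant, which is positive by (a).
\end{proof}

\subsection{The operator product expansion}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Surround the $u_i$ by disjoint half-balls, and choose $R=R(u)$ so that these lie in $\{|x|\le\e^{-\rho}R\}$. Surround the $v_j$ by small disjoint half-balls, and choose $r=r(v)>0$ so that these avoid $\{|x|\le r\}$. Let $x_i=(u_i,h_i)$ and $y_j=(v_j,h_j')$.

With $x_1,\dots,x_k$ added and labelled, the graph in $\{|x|\le R\}$ generates a state in $\Ecal_k$. Let $\nu_x$ be its law, restricted to the states in which no label is alone in its class. Let $F_y(\sigma)$ be the conditional probability of $\pi$ when $\{|x|\le r\}$ is in state $\sigma$ and $y_1,\dots,y_m$ are added. A label that is alone in its class remains alone, which rules out $\pi$. For $\varepsilon<r/R$, the Markov property therefore gives
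\[
 \tau_\pi(\varepsilon x_1,\dots,\varepsilon x_k,y_1,\dots,y_m)=\nu_xP_tF_y,\qquad t=\log\frac r{\varepsilon R}.
\]

The measure $\nu_x$ is obtained from the states of the $k$ small half-balls through a sub-Markov kernel that does not depend on the heights. The kernel vanishes if one of these states has a dead label, since the small half-balls avoid the collar of $\{|x|\le R\}$. As in \eqref{eq:npoint}, $\prod_ih_i^{-\Delta}\nu_x$ converges in total variation to a finite measure $\nu_u$. The same argument, applied to the $m$ half-balls around the $v_j$, shows that $\prod_j(h_j')^{-\Delta}F_y$ converges uniformly on $\Ecal_k$ to a bounded function $F_{\pi,v}$. The point $\varepsilon x_i$ has height $\varepsilon h_i$, so we obtain the exact formula
\begin{equation}\label{eq:radial}
 G_\pi(\varepsilon u,v)=\varepsilon^{-k\Delta}\,\nu_uP_tF_{\pi,v}.
\end{equation}
Insert \eqref{eq:spec} and use $\e^{-tD}=R^D\varepsilon^Dr^{-D}$. In a fixed basis of the range of $\Pi_M$, the assertion holds with $\mathbf a(u)=\nu_uR^D$ and $\mathbf b_\pi(v)=r^{-D}\Pi_MF_{\pi,v}$.
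\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(d)]
Take the one-block pattern. Fix a point $w\ne0$, and use the same radius $r$ for $v$ and for the one-point tuple $w$. Write $F_v$ for the function in \eqref{eq:radial} when $k=1$. Taking $k=1$ and $u=0$, and letting $\varepsilon\to0$, we get from Proposition~\ref{prop:PF} that
\[
 G_{m+1}(0,v)=c_2\,\mu(F_v),\qquad G_2(0,w)=c_2\,\mu(F_w),
\]
with the same constant $c_2$. It is positive by (a).

Now take $k=2$ and put $s=t/2$. Only trajectories on which both labels are alive at time $t$ contribute to \eqref{eq:radial}. By \eqref{eq:jcross}, those on which the labels are inequivalent at time $s$ have mass $O(\kappa(s)^2\cdot\kappa(s))=o(\e^{-\Delta t})$. On the other trajectories we merge the two labels at time $s$. This yields a measure $\nu'_s$ on $\Ecal_1$ of mass $O(\e^{-\Delta s})$, whose contribution is
\[
 \nu_s'Q_sF_v=\e^{-\Delta s}\nu'_s(\psi)\mu(F_v)+o(\e^{-\Delta t}).
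\]
Hence $\varepsilon^\Delta G_{m+2}(\varepsilon u,v)=\alpha(\varepsilon)G_{m+1}(0,v)+o(1)$ for some function $\alpha$. The same relation, with the same $\alpha$, holds for $w$ in place of $v$. There the formulas for $G_2$ and $G_3$ show that $\alpha(\varepsilon)\to(A_3/A)|u_1-u_2|^{-\Delta}$.
\end{proof}

\section{The Critical Point}\label{sec:crit}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
For $\lambda<\lambda_c$, the expected cluster size $1+\lambda\int\tau_\lambda(o,y)\dd y$ is finite. This is standard, and also follows from Lemma~\ref{lem:sharp} with $T=U=\Hd$. Since $\lambda_c\le\lambda_u$, and spheres have area of order $\e^{(d-1)r}$, Theorem~\ref{thm:two} gives $\Delta(\lambda)>d-1$.

Apply Lemma~\ref{lem:glue} to a ball of radius $\rho$ centred on the geodesic between two added vertices. This gives $\tau_\lambda(r+s)\ge c\tau_\lambda(r)\tau_\lambda(s)$ for $r,s>\rho$, with $c$ uniform in $\lambda\ge\lambda_c/2$. So $(c\tau_\lambda(r))^n\le\tau_\lambda(nr)$, and hence $c\tau_\lambda(r)\le\e^{-\Delta(\lambda)r}\le\e^{-(d-1)r}$ for $\lambda\in[\lambda_c/2,\lambda_c)$.

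The function $\lambda\mapsto\tau_\lambda(r)$ is the supremum of its continuous, non-decreasing finite-volume approximations, so it is left-continuous. Therefore
\begin{equation}\label{eq:critbound}
 \tau_{\lambda_c}(r)\le C\e^{-(d-1)r}.
\end{equation}

Put $\chi_s(\lambda)=\int\tau_\lambda(o,y)h(y)^s\dd y$, so that $\int\tau_\lambda(x,y)h(y)^s\dd y=h(x)^s\chi_s(\lambda)$. Construct the model at intensity $\lambda+\delta$ by adding vertices at intensity $\delta$, and cut a self-avoiding path at the added vertices. Mecke's formula and BK give
\begin{equation}\label{eq:sprinkle}
 \chi_s(\lambda+\delta)\le\sum_{j\ge0}\delta^j\chi_s(\lambda)^{j+1}.
\end{equation}

Take $s=(d-1)/2$. Since $\e^{-\dist(o,y)}\le2h(y)/(1+|y|^2)$, integrating \eqref{eq:critbound} over $\bar y$ gives
\[
 \chi_s(\lambda_c)\le C\int_0^\infty\Big(\frac h{1+h^2}\Big)^{(d-1)/2}\frac{\mathrm dh}h<\infty .
\]
By \eqref{eq:sprinkle}, $\chi_s(\lambda)<\infty$ for all $\lambda\le\lambda_c+\delta$, for some $\delta>0$. A unique infinite cluster would bound $\tau_\lambda$ away from zero, by FKG, and make $\chi_s(\lambda)$ infinite. Hence $\lambda_c<\lambda_u$, and Theorem~\ref{thm:two} applies at $\lambda_c$.

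Inequality \eqref{eq:sprinkle} with $s=0$ shows that $\chi_0(\lambda_c)=\infty$, so $\Delta(\lambda_c)\le d-1$. The reverse inequality follows from \eqref{eq:critbound}.

Finally, by the Schur test with test function $h^{(d-1)/2}$, the kernel $\tau_{\lambda_c}$ defines a bounded operator on $L^2(\Hd)$. Since $\tau_{\lambda_c}(o,\cdot)\in L^2(\Hd)$, the triangle $\iint\tau_{\lambda_c}(o,x)\tau_{\lambda_c}(x,y)\tau_{\lambda_c}(y,o)\dd x\dd y$ is finite.
\end{proof}

\section{Clusters in Slabs: Proofs}\label{sec:slabproof}

It remains to prove Proposition~\ref{prop:slab}. A crossing far from $\gamma$ travels a fixed horizontal distance at very small height. After a dilation, it becomes a very long horizontal connection in $\{h\le1\}$. Let $f(s)$ be the probability that, in $\xi^o$ restricted to $\{h\le1\}$, the vertex $o$ is connected to a vertex $y$ with $|\bar y|>s$.

\begin{lemma}\label{lem:horizontal}
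Let $\lambda<\lambda_u$. For every $p>0$ there is $C_p<\infty$ such that $f(s)\le C_ps^{-p}$ for all $s>0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:slab}]
By \eqref{eq:geom}, all vertices of a crossing of $S(0,L]$ that avoids $B_L^R$ have height at most $\delta=\e^L/\cosh R$. If $\delta\le1/2$, the horizontal distance between its ends is at least $\e^{\rho+1}-\delta-\e^\rho>1$. Its highest vertex $y$ is thus connected, within $\{h\le h(y)\}$, to a vertex at horizontal distance greater than $1/2$. By Mecke's formula, dilation invariance, and Lemma~\ref{lem:horizontal} with $p=d$,
\[
 q(R)\le\lambda\int_{|u|\le\e^L}\int_0^\delta f\Big(\frac1{2h}\Big)h^{-d}\dd h\dd u\le C\delta.\qedhere
\]
\end{proof}

We prove Lemma~\ref{lem:horizontal} in three stages. First, below $\lambda_u$ every cluster meets each horoball $\{h\ge a\}$ in a finite set. Second, if connections are confined to $\{h\le1\}$, the size of this set has an exponential moment. Third, dilation invariance turns this bound on the number of vertices into a bound on the horizontal extent.

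\subsection{Heavy clusters}

Call a set of vertices \emph{heavy} if, for some $a>0$, infinitely many of its elements lie in $\{h\ge a\}$. A finite union of sets that are not heavy is not heavy.

\begin{lemma}\label{lem:BK}
For every $\lambda>0$, there is a.s.\ at most one heavy cluster.
\end{lemma}

\begin{proof}
By ergodicity, the number of heavy clusters is a.s.\ constant. Consider adding an independent Poisson process on a ball $B$. This changes the law of $\xi$ to an equivalent one. Given $\xi$, it has positive probability of making the graph induced on $B$ connected. Taking $B$ large, we conclude that the constant is not $2$.

Suppose that it is at least $3$, and choose $B$ that meets three heavy clusters with positive probability. Choose a lattice $\Lambda=K\mathbb Z^{d-1}$ such that the horizontal translates $B+z$, $z\in\Lambda$, are disjoint. Call $z$ a \emph{trifurcation} if the graph induced on $B+z$ is non-empty and connected, and its removal splits its cluster into components of which at least three are heavy. We call these components the \emph{branches} at $z$. All degrees are finite, so removing finitely many vertices from a heavy cluster leaves a heavy component. By the modification above, $0$ is therefore a trifurcation with some probability $p_0>0$. Contract the graph on $B+z$ to a single vertex for every trifurcation $z$.

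Almost surely, every heavy branch contains a trifurcation. To see this, fix $a>0$. Let each vertex of height at least $a$ send unit mass to $z$ if it lies in a branch at $z$ containing no trifurcation. There is at most one such $z$ for each vertex. The column $[0,K)^{d-1}\times[a,\infty)$ has finite volume, so the expected mass sent from it is finite. By $\Lambda$-invariance, this equals the expected mass received by $0$. A heavy branch without trifurcations would deliver infinite mass for some rational $a$, so there is none.

We can therefore choose $n_0$ such that, with probability at least $3p_0/4$, the point $0$ is a trifurcation and three of its branches contain trifurcations in $[-n_0,n_0]^{d-1}$.

Let $Y$ be the set of trifurcations in $[-n,n]^{d-1}$. In each cluster, take a minimal subtree connecting its points of $Y$. The leaves lie in $Y$, and a point of $Y$ with three branches meeting $Y$ has degree at least $3$ in this tree. A finite tree has at least as many leaves as vertices of degree at least $3$. So at most half of the points of $Y$ have three branches meeting $Y$. Taking expectations,
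\[
 \tfrac34p_0\,\#\big(\Lambda\cap[-n+n_0,n-n_0]^{d-1}\big)\le\tfrac12p_0\,\#\big(\Lambda\cap[-n,n]^{d-1}\big),
\]
which is false for large $n$.
\end{proof}

\begin{lemma}\label{lem:light}
If $\lambda<\lambda_u$, then a.s.\ there is no heavy cluster.
\end{lemma}

\begin{proof}
Suppose otherwise. By ergodicity and Lemma~\ref{lem:BK}, there is a.s.\ exactly one heavy cluster. We show that the infinite cluster is then unique at every $\lambda'>\lambda$, which contradicts $\lambda<\lambda_u$.

\medskip\noindent\textbf{Step 1.} Heaviness can be defined using the horoballs centred at any ideal point $u$. By symmetry, for each $u$ there is a.s.\ a unique cluster $W_u$ that is heavy in this sense. For $u\ne v$, the probability of $\{W_u=W_v\}$ does not depend on the pair. It is $0$ or $1$, because the event is invariant under translations along the geodesic from $u$ to $v$.

It cannot be $0$. Otherwise, for distinct $u_1,u_2,\dots$, the clusters $W_{u_i}$ would a.s.\ be distinct. By rotation invariance, each meets a suitable fixed ball around $o$ with the same positive probability. The expected number of vertices in that ball would then be infinite.

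By Fubini's theorem, there is thus a.s.\ a cluster $W$ with $W_u=W$ for Lebesgue-almost every $u$. This characterisation of $W$ is equivariant under all isometries.

\medskip\noindent\textbf{Step 2.} Obtain $\xi'$ from $\xi$ by adding \emph{new} vertices at intensity $\lambda'-\lambda$. Put $U_j=\{x:\dist(x,W)\le jr_0/3\}$, and call a cluster \emph{$j$-close} if it has infinitely many vertices in $U_j$.

Every infinite cluster of $\xi'$ is a.s.\ $j$-close for some $j$. Otherwise it has a finite, non-empty set of vertices closest to $W$. Letting each of its vertices divide unit mass equally among these contradicts the mass transport principle.

For $j\ge1$, every $(j+1)$-close cluster of $\xi'$ is a.s.\ $j$-close. To prove this, let $\xi''$ be $\xi'$ without the new vertices in $U_j$, and condition on $\xi$ and $\xi''$. The deleted vertices form a Poisson process of intensity $\lambda'-\lambda$ on $U_j$, and their edges are unrevealed. For each $x\in U_{j+1}$, the set $U_j$ contains a ball of radius $r_0/3$ all of whose points are within $r_0$ of $x$. A $(j+1)$-close cluster of $\xi''$ supplies infinitely many disjoint such balls, so it is a.s.\ adjacent to infinitely many deleted vertices.

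Now suppose that a $(j+1)$-close cluster of $\xi'$ had only finitely many vertices in $U_j$. The deletion would split it into finitely many clusters of $\xi''$. One of them would be $(j+1)$-close and adjacent to only finitely many deleted vertices, which is impossible.

So every infinite cluster of $\xi'$ is $2$-close. Finally, let $\xi''$ instead be $\xi'$ without the new vertices adjacent to $W$. Given $\xi$ and $\xi''$, the deleted vertices form a Poisson process whose intensity on $U_1$ is at least $(\lambda'-\lambda)\varphi_0$. Their edges to vertices outside $W$ are unrevealed. As before, every $2$-close cluster of $\xi''$ other than $W$ is a.s.\ adjacent to a deleted vertex. A cluster of $\xi'$ that does not contain $W$ is a cluster of $\xi''$ adjacent to no deleted vertex. Hence every infinite cluster of $\xi'$ contains $W$.
\end{proof}

\subsection{Exponential moments}

For $x\in U$, let $\C_U(x)$ be the cluster of $x$ in $\xi^x$ restricted to $U$.

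\begin{lemma}\label{lem:sharp}
Let $T\subset U\subset\Hd$ be Borel sets, and put $N(x)=\#(\C_U(x)\cap T)$. Let $0<\lambda<\lambda'$ and $s\in(0,1)$. If $\E_{\lambda'}[s^{N(y)}]\ge\lambda/\lambda'$ for all $y\in U$, then $\E_\lambda[s^{-N(x)}]\le\lambda'/\lambda$ for all $x\in U$.
\end{lemma}

\begin{proof}
Let $V\subset U$ be a finite set of added vertices, and let $w\colon U\to[0,1]$ be measurable. Write $\C(V)$ for the union of the clusters of the points of $V$, and $\C_k(V)$ for the set of vertices within graph distance $k$ of $V$. With subscripts denoting intensity functions on $U$, put
\[
 Z(V,w)=\E_{\lambda'w}\big[s^{\#(\C(V)\cap T)}\big],\qquad
 Y_k(V,w)=\E_{\lambda w}\big[s^{-\#(\C_k(V)\cap T)}\big].
\]
Let $\vartheta=\lambda/\lambda'$. By FKG, monotonicity in $w$, and the hypothesis,
\begin{equation}\label{eq:Z}
 Z(V,w)\ge Z(V\cup\{y\},w)\ge Z(V,w)Z(\{y\},w)\ge\vartheta Z(V,w).
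\end{equation}

We prove by induction on $k$ that $Y_k(V,w)Z(V,w)\le1$ for all $V$ and $w$. The case $k=0$ is clear. Put $w'=w\prod_{v\in V}(1-\varphi(v,\cdot))$. At intensity $\lambda w$, the Poisson neighbours of $V$ form a finite Poisson process $V'$ of intensity $\lambda(w-w')$. The other Poisson vertices form an independent process of intensity $\lambda w'$.

Write $\mathbf E$ for expectation over $V'$. Replacing $\lambda$ by $\lambda'$ changes the law of $V'$ by the density $\vartheta^{-\#V'}/\mathbf E[\vartheta^{-\#V'}]$. The factors $s^{\pm\#(V\cap T)}$ cancel in the product $Y_{k+1}Z$, so the induction hypothesis gives
\[
 Y_{k+1}(V,w)Z(V,w)\le\mathbf E\Big[\frac1{Z(V',w')}\Big]\,
 \frac{\mathbf E\big[\vartheta^{-\#V'}Z(V',w')\big]}{\mathbf E[\vartheta^{-\#V'}]} .
\]
By \eqref{eq:Z}, both $1/Z(V',w')$ and $\vartheta^{-\#V'}Z(V',w')$ are increasing in $V'$. Their product is $\vartheta^{-\#V'}$, so the right-hand side is at most $1$ by FKG. This completes the induction. Now take $V=\{x\}$ and $w=1$, and let $k\to\infty$.
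\end{proof}

From now on, $U=\{h\le1\}$.

\begin{lemma}\label{lem:expmom}
Let $\lambda<\lambda_u$ and $a\in(0,1)$. There is $c>0$ such that
\[
 \sup_{x\in U}\E_\lambda\exp\Big(c\,\#\big(\C_U(x)\cap\{h\ge a\}\big)\Big)<\infty .
\]
\end{lemma}

\begin{proof}
Fix $\lambda'\in(\lambda,\lambda_u)$. At this intensity, let $N_a$ be the number of vertices of height at least $a$ in the cluster of $o$ in all of $\xi^o$. By Lemma~\ref{lem:light}, $N_a$ is a.s.\ finite. So $\E_{\lambda'}[s^{N_a}]\ge\lambda/\lambda'$ for some $s<1$.

Let $y\in U$. The translation and dilation taking $y$ to $o$ map $\{h\ge a\}$ onto $\{h\ge a/h(y)\}$. This is contained in $\{h\ge a\}$, because $h(y)\le1$. Hence, at intensity $\lambda'$, the variable $\#(\C_U(y)\cap\{h\ge a\})$ is stochastically dominated by $N_a$ for every $y\in U$. The claim follows from Lemma~\ref{lem:sharp}.
\end{proof}

\subsection{Horizontal decay}

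\begin{proof}[Proof of Lemma~\ref{lem:horizontal}]
By \eqref{eq:geom}, edges in $U$ have horizontal length at most $\bar\rho=2\sinh(\rho/2)$. Put
\[
 a=\min\{1/16,\e^{-\rho}\},\qquad T=\{a<h\le1\},\qquad T'=\{a\e^{-\rho}<h\le1\},
\]
and
\[
 g(s)=\sup_{x\in T}\E\,\#\{y\in\C_U(x)\cap T':|\bar y-\bar x|\ge s\}.
\]
Lemma~\ref{lem:expmom} gives $g(0)<\infty$.

Moreover, $g(s)\to0$ as $s\to\infty$. Indeed, we may assume that $\bar x=0$. Then $\C_U(x)\setminus\{x\}$ lies in the union of those clusters of $\xi$ restricted to $U$ that meet a fixed ball, independent of $x$. By Mecke's formula and Lemma~\ref{lem:expmom}, the number of vertices of this union in $T'$ has finite mean. Dominated convergence applies.

For $b\in(0,a)$, let $f_b(s)$ be the supremum over $x\in T$ of the probability that an added vertex at $x$ is connected, within $\{b<h\le1\}$, to a vertex at horizontal distance greater than $s$. Such a connection uses at least $s/\bar\rho$ vertices of height above $b$. So, by Lemma~\ref{lem:expmom},
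\[
 m_b:=\sup_{s>0}s^pf_b(s)<\infty .
\]
We must bound $m_b$ uniformly in $b$. For this we show that, for $s\ge16\bar\rho$,
\begin{equation}\label{eq:recursion}
 f_b(s)\le g(s/4)\,f_b(s/2)+g(0)\,f_b(2s).
\end{equation}
Take a self-avoiding path $y_0=x,y_1,\dots$ in $\{b<h\le1\}$ that starts at $x\in T$ and reaches horizontal distance greater than $s$. Write $d_i=|\bar y_i-\bar x|$.

\medskip\noindent\emph{Case 1: some $y_i\in T$ has $s/4\le d_i\le s/2$.} Then $x$ is connected to $y_i$. Disjointly from this, $y_i$ is connected to a vertex at horizontal distance greater than $s/2$ from itself. By Mecke's formula and BK, the probability that such a path exists is at most $g(s/4)f_b(s/2)$.

\medskip\noindent\emph{Case 2: there is no such vertex.} Let $n$ be the first index with $d_n>s/2$, and let $i$ be the last index before $n$ with $y_i\in T$. Then $d_i<s/4$, while $d_{n-1}>s/2-\bar\rho>s/4$. So $i<n-1$.

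The path $y_{i+1},\dots,y_{n-1}$ lies in $\{b<h\le a\}$ and starts at a height in $(a\e^{-\rho},a]$. Its ends are at horizontal distance greater than $s/4-2\bar\rho\ge s/8$. Dilate by $1/a$. The image lies in $\{b<h\le1\}$, starts in $T$, and covers a horizontal distance greater than $s/(8a)\ge2s$. Also $y_{i+1}\in T'$. Splitting the original path at $y_{i+1}$, and using Mecke's formula and BK again, we bound the probability of this case by $g(0)f_b(2s)$. This proves \eqref{eq:recursion}.

\medskip
It suffices to treat $p$ so large that $2^{-p}g(0)\le1/4$. Choose $s_0\ge16\bar\rho$ with $2^pg(s_0/4)\le1/4$. Neither choice involves $b$. For $s\ge s_0$, inequality \eqref{eq:recursion} gives $s^pf_b(s)\le m_b/2$. For $s\le s_0$ we have $s^pf_b(s)\le s_0^p$. Since $m_b$ is finite, it follows that $m_b\le s_0^p$. Letting $b\searrow0$ gives $f(s)\le(s_0/s)^p$.
\end{proof}

This completes the proof of Proposition~\ref{prop:slab}, and with it the proofs of Theorems~\ref{thm:two}--\ref{thm:crit}.

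\end{document}
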